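\documentclass[12pt,a4paper]{amsart}
\usepackage[a4paper,margin=2.4cm]{geometry}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\B}{\mathcal B}

\title{On roots and parabolic subgroups of Artin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 20F36; Secondary 20F65, 22D05, 16E40}

\begin{document}

\begin{abstract}
Parabolic subgroups of Artin groups are now known to be closed under intersection. We show that they are also closed under taking roots, and that the powers of an element normalizing a standard parabolic subgroup $A_X$ either lie in $A_X$ or leave it at least at unit speed. For $X=\emptyset$ this is the optimal inequality $|g^n|\ge n$, valid for every non-trivial element of every Artin group. It follows that all Artin groups are $lcH$-slender, as conjectured by M\"oller, Paris and Varghese. The proof applies Smith theory to traces of complexes of bimodules over a zigzag algebra.
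\end{abstract}

\maketitle

\section{Introduction}

Artin groups have very short presentations, and yet little is known in general about the powers of their elements. Let $\Gamma$ be a finite simplicial graph in which each edge $\{s,t\}$ carries an integer $m_{st}\ge2$. Its \emph{Artin group} is
\[
A_\Gamma=\langle V(\Gamma)\mid \underbrace{sts\cdots}_{m_{st}}=\underbrace{tst\cdots}_{m_{st}}\text{ for }\{s,t\}\in E(\Gamma)\rangle .
\]
Words are written in the \emph{positive} letters $s\in V(\Gamma)$ and the \emph{negative} letters $s^{-1}$, and $|g|$ is the word length of $g\in A_\Gamma$.

\subsection{Intersections and roots}

A subset $X\subset V(\Gamma)$ generates a \emph{standard parabolic subgroup} $A_X$. The conjugates of $A_X$ are called \emph{parabolic}, and \emph{complete} if $X$ spans a complete graph. M\"oller, Paris and Varghese \cite[Theorem 1.1]{MPV} proved that a complete parabolic subgroup meets every parabolic subgroup in a parabolic subgroup, provided that parabolic subgroups are closed under intersection inside each complete $A_X$. They expected the first of the following two properties to hold always. A recent preprint of OpenAI \cite{OA} proves this, and here we establish the second.
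\begin{itemize}
\item {\bf Property (Int++):} If $P_1$ and $P_2$ are parabolic, then so is $P_1\cap P_2$.
\item {\bf Property (Root):} If $P_1$ and $P_2$ are parabolic, then the elements having a positive power in $P_1$ and a positive power in $P_2$ form a parabolic subgroup, namely $P_1\cap P_2$.
\end{itemize}
Closure of parabolic subgroups under roots was known for particular classes, such as spherical type \cite{CGGW} and large type \cite{CMV}. We prove it in general, together with a quantitative form.

\begin{theorem}\label{Parabolic}
Let $A_\Gamma$ be an Artin group, $X\subset V(\Gamma)$, $g\in A_\Gamma\setminus A_X$ and $n\ge1$.
\begin{enumerate}
\item The power $g^n$ does not lie in $A_X$.
\item If $g$ normalizes $A_X$, then every element of the coset $A_Xg^n$ has length at least $n$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{Root}
Every Artin group has property (Root). Moreover, a subgroup and its finite index subgroups are contained in the same parabolic subgroups.
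\end{corollary}

The heart of the matter is the case $X=\emptyset$, which we prove in a sharper form.

\begin{theorem}\label{Length}
Let $g$ be a non-trivial element of an Artin group. At least one of the following holds.
\begin{enumerate}
\item For all $n\ge1$, every word representing $g^n$ has at least $n$ positive letters.
\item For all $n\ge1$, every word representing $g^n$ has at least $n$ negative letters.
\end{enumerate}
In particular $|g^n|\ge n$, and $|g^n|\ge 2n$ if the exponent sum of $g$ is zero.
\end{theorem}

Both bounds are attained, by $g=s$ and by $g=st^{-1}$ for distinct generators $s,t$. Thus every Artin group is translation discrete, and the least value of $\lim_n|g^n|/n$ over $g\neq1$ is exactly $1$. Translation discreteness was known in spherical type and for Garside groups \cite{Bestvina,Lee}. For general Artin groups torsion-freeness follows from \cite{OAK}, but we know of no published result that excludes distorted cyclic subgroups or infinitely divisible elements.

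We use two results of \cite{OA}, stated below as Theorems \ref{Intersection} and \ref{Faithful}: property (Int++), and a faithful action of $A_\Gamma$ by complexes of graded bimodules. We show that the trace of the complex of $g$ or of $g^{-1}$ has homology in degree $-2$. Smith theory then produces homology in degree at most $-2n$ for the $n$-th power, whereas one letter lowers degrees by at most $2$.

Both steps have precursors. Traces of braid complexes were studied by Auroux, Grigsby and Wehrli \cite{AGW}, and Baldwin and Grigsby \cite{BG} detected the trivial braid with sutured annular Khovanov homology. Smith inequalities for the Hochschild homology of tensor powers appear in work of Lipshitz and Treumann \cite{LT}, and for periodic links in \cite{SZ}. The description of fixed points that we use goes back to B\"okstedt, Hsiang and Madsen \cite{BHM}. We prove the version that we need.

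We have not been able to remove the hypothesis in Theorem \ref{Parabolic}(2).

\begin{question}
Does every element of $A_Xg^n$ have length at least $n$, for all $g\notin A_X$?
\end{question}

\subsection{Automatic continuity}

A discrete group $G$ is \emph{$lcH$-slender} if all homomorphisms from locally compact Hausdorff groups to $G$ are continuous. Dudley \cite{Dudley} proved this for free groups, using the growth of the lengths of powers. It is known for right-angled and spherical Artin groups \cite{KV} and for FC-type \cite{KMV}. In \cite[Theorems 1.7 and 1.9]{MPV} the problem for $A_\Gamma$ is reduced to its complete parabolic subgroups under an intersection hypothesis, and all Artin groups are conjectured to be $lcH$-slender. The intersection hypothesis is removed in \cite{OA}, which leaves the complete case. We prove the conjecture.

\begin{theorem}\label{Slender}
Let $A_\Gamma$ be an Artin group and $L$ a locally compact Hausdorff group. Every homomorphism $\psi\colon L\to A_\Gamma$ has open kernel. If $L$ is almost connected, then $\psi$ is trivial.
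\end{theorem}

\section{Groups and algebras associated to graphs}

This section collects the tools for parabolic subgroups and for complexes of bimodules.

\subsection{Parabolic subgroups and retractions}

\begin{theorem}[{\cite[Theorem 1.1]{OA}}]\label{Intersection}
The intersection of two parabolic subgroups of an Artin group is parabolic.
\end{theorem}

Let $\theta\colon A_\Gamma\to W_\Gamma$ be the projection to the Coxeter group, whose length function is denoted by $\lg$. Fix $X\subset V(\Gamma)$. An element $w\in W_\Gamma$ is \emph{$X$-reduced} if it is the shortest element of $W_Xw$. Equivalently, $w^{-1}$ sends the simple root of each $x\in X$ to a positive root. In that case $\lg(uw)=\lg(u)+\lg(w)$ for all $u\in W_X$ \cite{Bourbaki}.

Given a word $s_1^{\epsilon_1}\cdots s_l^{\epsilon_l}$, let $w_j$ be the $X$-reduced element of $W_Xs_1\cdots s_j$, with $w_0=1$, and put $t_j=w_{j-1}s_jw_{j-1}^{-1}$. Replace the $j$-th letter by $t_j^{\epsilon_j}$ if $t_j\in X$, and delete it otherwise.

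\begin{proposition}[{\cite{CP}, \cite[Proposition 2.3]{BP}}]
This rule induces a well-defined map $\pi_X\colon A_\Gamma\to A_X$, which is the identity on $A_X$.
\end{proposition}

In \cite{BP} the reflection $w_js_jw_j^{-1}$ is used for negative letters. This gives the same rule, because if either reflection lies in $X$ then $w_j=w_{j-1}$. Note that the rule increases neither the number of positive letters nor the number of negative letters. The next lemma is in the spirit of \cite{DGM}.

\begin{lemma}\label{Complement}
Let $N_X$ be the normalizer of $A_X$ and $U_X=\{g\in N_X\mid\pi_X(g)=1\}$. Then $U_X$ is a subgroup, $N_X=A_XU_X$, and $\pi_X(au)=a$ for all $a\in A_X$ and $u\in U_X$.
\end{lemma}

\begin{proof}
Let $g\in N_X$ and let $v$ be the $X$-reduced element of $W_X\theta(g)$. Since $v$ normalizes $W_X$, it is also the shortest element of $vW_X$. For $x\in X$ we get
\[
\lg(v)+1=\lg(vx)=\lg(vxv^{-1})+\lg(v).
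\]
Hence conjugation by $v$ permutes $X$, and it induces an automorphism $\phi_g$ of $A_X$. Moreover $v^{-1}$ permutes the simple roots of $X$. So $vw$ is $X$-reduced whenever $w$ is.

Apply the rule to a word for $g$ followed by a word for some $h\in A_\Gamma$. Along the second part, the elements $w_j$ and $t_j$ belonging to $h$ are replaced by $vw_j$ and $vt_jv^{-1}$. Therefore
\[
\pi_X(gh)=\pi_X(g)\,\phi_g(\pi_X(h)).
\]
This shows that $U_X$ is closed under products and, taking $h=g^{-1}$, under inverses. For $a\in A_X$ we have $v=1$, so $\pi_X(ah)=a\pi_X(h)$. In particular $\pi_X(g)^{-1}g\in U_X$ for $g\in N_X$.
\end{proof}

\subsection{Zigzag algebras}

Let $\Theta$ be a finite graph without loops, possibly with multiple edges. Each edge gives two opposite arrows $a$ and $a^*$. The \emph{zigzag ring} $\Lambda$ of $\Theta$ \cite{HK} has a $\Z$-basis $\B$ consisting of an idempotent $e_\alpha$ of degree $0$ and an element $z_\alpha$ of degree $2$ for each vertex $\alpha$, and of the arrows, which have degree $1$. The $e_\alpha$ are orthogonal with sum $1$, and $z_\alpha=e_\alpha z_\alpha e_\alpha$. An arrow $a$ from $\alpha$ to $\beta$ satisfies $a=e_\alpha ae_\beta$ and $aa^*=z_\alpha$. All other products of basis elements of positive degree vanish. In particular, \emph{$\B\cup\{0\}$ is closed under multiplication}.

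Put $e_\alpha^*=z_\alpha$ and $z_\alpha^*=e_\alpha$. Let $\tau$ be the linear form with value $1$ on each $z_\alpha$ and $0$ on the rest of $\B$. For $b,c\in\B$ the number $\tau(bc)=\tau(cb)$ is $1$ if $c=b^*$ and $0$ otherwise.

We extend scalars to a field $k$, and keep the letter $\Lambda$. Bimodules are graded and finite dimensional, and their morphisms preserve the grading. The word \emph{degree} on its own always refers to this grading, and the shift $\langle d\rangle$ raises degrees by $d$. \emph{Complexes} are bounded cochain complexes of bimodules, $\simeq$ denotes homotopy equivalence, and $\otimes$ means $\otimes_\Lambda$. The projective bimodules are the direct sums of shifts of the bimodules
\[
R_{\alpha\beta}=\Lambda e_\alpha\otimes_k e_\beta\Lambda .
\]
The \emph{trace} and the \emph{center} of a bimodule $M$ are
\[
M_\natural=M/\operatorname{span}\{xm-mx\mid x\in\Lambda,\ m\in M\},\qquad
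M^\natural=\{m\mid xm=mx\text{ for all }x\in\Lambda\}.
\]
Both functors are applied to complexes term by term. We recall a classical property of Higman's map.

\begin{lemma}\label{Higman}
The formula $\gamma(m)=\sum_{b\in\B}bmb^*$ defines a natural map $M_\natural\to M^\natural$ which raises degrees by $2$. It is bijective if $M$ is projective.
\end{lemma}

\begin{proof}
Identify $\Lambda\otimes_k\Lambda$ with $\operatorname{End}_k(\Lambda)$ by sending $u\otimes_k v$ to $y\mapsto u\tau(vy)$. Then $\sum xb\otimes_k b^*$ and $\sum b\otimes_k b^*x$ both become left multiplication by $x$, so $\gamma(m)$ is central. Likewise $\sum bx\otimes_k b^*$ and $\sum b\otimes_k xb^*$ both become right multiplication by $x$, so $\gamma(xm)=\gamma(mx)$.

For $M=\Lambda\otimes_k\Lambda$, the map $x\mapsto x\otimes_k1$ identifies $\Lambda$ with $M_\natural$. The center $M^\natural$ consists of the endomorphisms commuting with all left multiplications, that is, of the right multiplications. As $\gamma(x\otimes_k1)$ is right multiplication by $x$, the map $\gamma$ is bijective. Bijectivity passes to shifts, sums and summands.
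\end{proof}

\subsection{The action on complexes}

Suppose that for each $s\in V(\Gamma)$ we are given a set $I_s$ of pairwise non-adjacent vertices of $\Theta$. Define
\[
F_s=\Bigl[\,\bigoplus_{\alpha\in I_s}R_{\alpha\alpha}\longrightarrow\Lambda\Bigr],\qquad
F_{s^{-1}}=\Bigl[\Lambda\longrightarrow\bigoplus_{\alpha\in I_s}R_{\alpha\alpha}\langle-2\rangle\Bigr],
\]
with $\Lambda$ in cohomological degree $0$. The first map is multiplication, and the second sends $1$ to $\sum_{\alpha\in I_s}\gamma(e_\alpha\otimes_ke_\alpha)$. For a word $w$, let $F_w$ be the tensor product of the complexes of its letters. These complexes are defined over $\Z$. The construction is due to Khovanov and Seidel \cite{KS} and Huerfano and Khovanov \cite{HK}, and to Heng and Licata \cite{HL} for arbitrary labels.

\begin{theorem}[\cite{OA}]\label{Faithful}
For every $\Gamma$ one can choose $\Theta$ and the sets $I_s$ so that the following hold over $k=\C$.
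\begin{enumerate}
\item If the words $w$ and $w'$ represent the same element of $A_\Gamma$, then $F_w\simeq F_{w'}$.
\item If $F_w\simeq\Lambda$, then $w$ represents the identity.
\end{enumerate}
\end{theorem}

Here is how to read this in \cite{OA}. Take $X=\emptyset$ in Section 2 of that paper. The algebra $Z$ constructed there has vertices $(i,L)$, and no arrows between vertices with the same $i$. Its degree two part consists of one line at each vertex, and it carries a symmetric trace that pairs opposite arrow spaces perfectly. A choice of dual bases therefore identifies $Z$ with a zigzag algebra $\Lambda$, and the trace with $\tau$. The set $I_s$ consists of the vertices $(s,L)$. Part (1) is the proposition ``The categorical action''. Part (2) follows from the stabilizer theorem $H(S,1)=A_X$, formulated in Section 1.2 there. For $X=\emptyset$ it says that only the identity fixes a certain family of projective modules up to homotopy.

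We fix such a choice from now on.

\subsection{Lowest degrees}

For a complex $M$, let $\nu(M)$ be the least degree $d$ with $H^*(M)_d\ne0$, and put $\nu(M)=\infty$ if $M$ is acyclic.

\begin{lemma}\label{Lowest}
Let $M$ and $N$ be complexes over a field.
\begin{enumerate}
\item If the terms of $N$ are projective as left modules, then $\nu(M\otimes N)\ge\nu(M)+\nu(N)$.
\item If the terms of $M$ are projective bimodules, then $\nu(M_\natural)\ge\nu(M)$.
\end{enumerate}
\end{lemma}

\begin{proof}
As a complex of left modules, $N$ is homotopy equivalent to a complex $N'$ of projectives whose differential takes values in $\Lambda_{>0}N'$. The lowest degree part of $N'$ survives in cohomology, so $N'$ lives in degrees $\ge\nu(N)$. The part $M'$ of $M$ of degree $\ge\nu(M)$ is a subcomplex of bimodules, and its inclusion is a quasi-isomorphism. Hence $M\otimes N$ has the same cohomology as $M'\otimes N'$, which proves (1). For (2), replace $M$ in the same way by a minimal complex of projective bimodules.
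\end{proof}

\section{Smith theory for Artin groups}

In this section we prove Theorem \ref{Length}.

\subsection{Traces detect the identity}

Call a complex $F$ \emph{standard} if it comes with decompositions $F^0=\Lambda\oplus K^0$ and $F^i=K^i$ for $i\ne0$, where all $K^i$ are projective bimodules. Tensor products of standard complexes are standard. In particular, every $F_w$ is standard.

\begin{proposition}\label{Detect}
Suppose that the word $w$ represents a non-trivial element of $A_\Gamma$. Then over $\Q$, at least one of $(F_w)_\natural$ and $(F_{w^{-1}})_\natural$ has non-zero cohomology in degree $-2$.
\end{proposition}

\begin{proof}
We may extend scalars to $\C$. Put $F=F_w$ and $F'=F_{w^{-1}}$, and assume that both traces are acyclic in degree $-2$.

For a chain map $f$ between standard complexes, let $\epsilon(f)\colon\Lambda\to\Lambda$ be its component between the two distinguished summands. By Lemma \ref{Higman}, a non-zero morphism $\Lambda\to R_{\alpha\beta}\langle d\rangle$ requires $d\le-2$. A non-zero morphism $R_{\alpha\beta}\langle d\rangle\to\Lambda$ requires $d\ge0$. So no non-zero endomorphism of $\Lambda$ factors through a projective bimodule. It follows that $\epsilon$ respects composition and vanishes on null-homotopic maps. In particular, it takes homotopy equivalences to automorphisms.

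The trace $\Lambda_\natural$ vanishes in degree $-2$. By Lemma \ref{Higman}, the chain map
\[
\gamma\colon (F_\natural)_{-2}\longrightarrow (F^\natural)_0
\]
is therefore injective, and its image is the acyclic subcomplex with terms $((K^i)^\natural)_0$. The differential of $1\in\Lambda\subset F^0$ is a cocycle of this subcomplex. Hence it is also the differential of some $\kappa\in((K^0)^\natural)_0$. The central cocycle $1-\kappa$ defines a chain map $\eta\colon\Lambda\to F$ with $\epsilon(\eta)=\mathrm{id}$. In the same way we find $\eta'\colon\Lambda\to F'$ with $\epsilon(\eta')=\mathrm{id}$.

By Theorem \ref{Faithful}(1) there is a homotopy equivalence $\rho\colon F\otimes F'\to\Lambda$. The composite $\rho\circ(\eta\otimes\eta')\colon\Lambda\to\Lambda$ equals $\epsilon(\rho)$, so it is an automorphism. It factors through $\eta$ and also through $\eta'$. Thus $F\cong\Lambda\oplus G$ and $F'\cong\Lambda\oplus G'$ as complexes, and
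\[
\Lambda\simeq F\otimes F'\cong\Lambda\oplus G\oplus G'\oplus(G\otimes G').
\]
Comparing the dimensions of the cohomology, we see that $G$ is acyclic. Its terms are projective by the Krull--Schmidt theorem, so $G$ is contractible. Hence $F\simeq\Lambda$, contradicting Theorem \ref{Faithful}(2).
\end{proof}

\subsection{Simplicial models}

Smith theory applies to spaces, so we first realize our complexes by simplicial sets. For a pointed set $Y$, let $\Z[Y]$ be the free abelian group on $Y$ with the base point identified with $0$.

A \emph{biset} is a pointed set $Y$ together with a graded bimodule structure on $\Z[Y]$ over the zigzag ring, subject to two conditions: $\B Y$ and $Y\B$ are contained in $Y$, and each element of $Y$ lies in some $e_\alpha\Z[Y]_de_\beta$. We write $Y_{\alpha\beta d}$ for the pointed subset of such elements. Morphisms of bisets are the pointed maps that induce morphisms of graded bimodules. The basic example is
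\[
S_{\alpha\beta d}=\{b\otimes_\Z b'\mid b,b'\in\B,\ be_\alpha=b,\ e_\beta b'=b'\}\cup\{0\},
\]
the standard basis of $R_{\alpha\beta}\langle d\rangle$ together with $0$. A finite wedge of these bisets is called \emph{free}. Each non-zero element of a free biset is uniquely of the form $b\xi b'$, with $b,b'$ as above and $\xi$ the generator $e_\alpha\otimes_\Z e_\beta$ of a wedge summand.

A \emph{model} is a simplicial biset $Y$ which has finitely many non-degenerate simplices and is free in each simplicial dimension. Its reduced normalized chain complex $C(Y;k)$, with dimensions negated, is a complex of projective bimodules.

\begin{lemma}\label{Model}
Let $E$ be a complex of projective bimodules over $\Q$. There is a model $Y$ such that $C(Y;\Q)$ is homotopy equivalent to a cohomological shift of $E$.
\end{lemma}

\begin{proof}
We use induction on the total number of indecomposable summands of the terms of $E$. For $E=0$ take a point. Otherwise, split off a summand $R_{\alpha\beta}\langle d\rangle$ of the leftmost term. What remains is a subcomplex $E'$, and $E$ is the cone of a map $\varphi$ from a cohomological shift of $R_{\alpha\beta}\langle d\rangle$ to $E'$. By induction we may assume, after shifting, that $E'\simeq C(Y';\Q)$ for a model $Y'$. The homotopy class of $\varphi$ is then a class $c\in\widetilde H_m(Y'_{\alpha\beta d};\Q)$ for some $m$.

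The suspension $Y'\wedge S^1$ is again a model, and passing to it shifts all the data. By Serre's theorem, rational stable homotopy agrees with reduced rational homology \cite{Serre}. So after finitely many suspensions we have $m\ge1$, and a non-zero multiple of $c$ lies in the image of the Hurewicz map. By simplicial approximation \cite[III.4]{GJ}, this multiple is represented by a pointed simplicial map $K\to Y'_{\alpha\beta d}$, where $K=\operatorname{sd}^j\Delta^m/\operatorname{sd}^j\partial\Delta^m$ for some $j$.

This map extends uniquely to a morphism of simplicial bisets $S_{\alpha\beta d}\wedge K\to Y'$. Let $Y$ be its reduced mapping cone. In each dimension $Y$ is the wedge of $Y'$ with finitely many copies of $S_{\alpha\beta d}$, so $Y$ is a model. The complex $C(Y;\Q)$ is homotopy equivalent to the cone of a non-zero multiple of $\varphi$, and hence to $E$.
\end{proof}

We use Smith's theorem in the following form \cite[Chapter III]{Bredon}: if a group of prime order $p$ acts on a finite pointed simplicial set whose reduced homology with coefficients in $\Fp$ vanishes, then the reduced $\Fp$-homology of the fixed point set vanishes too.

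\begin{lemma}\label{Smith}
Let $Y$ be a model, $p$ a prime and $E=C(Y;\Fp)$. If $H^*(E_\natural)_d\ne0$, then $H^*((E^{\otimes p})_\natural)_{pd}\ne0$.
\end{lemma}

\begin{proof}
For $n\ge1$, let $Y^{[n]}$ be the quotient of the smash power $Y^{\wedge n}$ by the relations that move an element of $\B$ from the right of the $i$-th factor to the left of the $(i+1)$-st factor, where $i$ is taken modulo $n$. This is a finite pointed simplicial set, and it is the wedge of its parts of fixed total degree. Its linearization over $\Fp$ is the diagonal of the multisimplicial vector space
\[
(r_1,\dots,r_n)\longmapsto\bigl(\Fp[Y_{r_1}]\otimes\cdots\otimes\Fp[Y_{r_n}]\bigr)_\natural ,
\]
where $Y_r$ is the biset of $r$-simplices. By the Eilenberg--Zilber theorem \cite[IV.2]{GJ}, the reduced homology of $Y^{[n]}$ is the cohomology of $(E^{\otimes n})_\natural$, compatibly with degrees.

The cyclic group of order $p$ acts on $Y^{[p]}$ by rotating the factors. The diagonal $y\mapsto y\wedge\dots\wedge y$ induces a simplicial map $Y^{[1]}\to Y^{[p]}$ which multiplies degrees by $p$. We claim that it is an isomorphism onto the fixed point set.

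This can be checked in each dimension, where $Y_r$ is free. Send $b_1\xi_1b_1'\wedge\dots\wedge b_n\xi_nb_n'$ to
\[
(\xi_1,\ b_1'b_2,\ \xi_2,\ b_2'b_3,\ \dots,\ \xi_n,\ b_n'b_1),
\]
or to the base point if one of the products vanishes. This identifies the $r$-simplices of $Y^{[n]}$ other than the base point with the sequences $(\xi_1,c_1,\dots,\xi_n,c_n)$. Here the $\xi_i$ are generators, and $c_i\in\B$ runs from the right vertex of $\xi_i$ to the left vertex of $\xi_{i+1}$. For $n=p$, the sequences fixed by rotation are exactly those of the form $(\xi,c,\dots,\xi,c)$. The claim follows.

So the degree $d$ part of $Y^{[1]}$ is the fixed point set in the degree $pd$ part of $Y^{[p]}$. Now apply Smith's theorem.
\end{proof}

\subsection{Growth of tensor powers}

\begin{proposition}\label{Projective}
Let $E$ be a complex of projective bimodules over $\Q$ with $H^*(E_\natural)_d\ne0$. Then $\nu(E^{\otimes n})\le nd$ for all $n\ge1$.
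\end{proposition}

\begin{proof}
By Lemma \ref{Model} we may assume that $E=C(Y;\Q)$ for a model $Y$. Put $E_p=C(Y;\Fp)$. The complexes $E_\natural$ and $(E_p)_\natural$ are obtained from the reduced integral chain complex of $Y^{[1]}$ by change of scalars. Hence $H^*((E_p)_\natural)_d\ne0$ for every prime $p$. Lemmas \ref{Smith} and \ref{Lowest}(2) give
\[
\nu(E_p^{\otimes p})\le pd .
\]
Fix $n$. The complexes $E^{\otimes n}$ and $E_p^{\otimes n}$ also come from a single finite complex of finitely generated free abelian groups. So $\nu(E_p^{\otimes n})=\nu(E^{\otimes n})$ for all large $p$. Choose $c\ge0$ such that all simplices of $Y$ have degree at least $-c$. For large $p$, Lemma \ref{Lowest}(1) now yields
\[
pd\ \ge\ \lfloor p/n\rfloor\,\nu(E^{\otimes n})-nc .
\]
Divide by $p$ and let $p$ tend to infinity.
\end{proof}

A standard complex has one summand that is not projective. We replace this summand by a truncated resolution and control the error.

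\begin{proposition}\label{Growth}
Let $F$ be a standard complex over $\Q$ with $H^*(F_\natural)_{-2}\ne0$. Then $\nu(F^{\otimes n})\le-2n$ for all $n\ge1$.
\end{proposition}

\begin{proof}
Suppose that $\nu(F^{\otimes n})\ge-2n+1$ for some $n$, and put $\lambda=2-1/n$. By Lemma \ref{Lowest}(1) there is a constant $c\ge0$ with
\begin{equation}\label{slow}
\nu(F^{\otimes m})\ge-\lambda m-c\qquad\text{for all }m\ge0 .
\end{equation}

The normalized bar resolution of $\Lambda$ relative to $\Lambda_0$ has as its $i$-th term the projective bimodule
\[
\Lambda\otimes_{\Lambda_0}(\Lambda_{>0})^{\otimes_{\Lambda_0}i}\otimes_{\Lambda_0}\Lambda,
\]
which lives in degrees $\ge i$. Let $T$ be the complex formed by the terms with $i\le r$, and let $D$ be the cone of $T\to\Lambda$. Then $D$ lives in non-negative degrees and $\nu(D)>r$. Put $E=T\otimes F$ and $J=D\otimes F$. Thus $E$ is a complex of projective bimodules, and $J$ is the cone of $E\to F$.

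We claim that, for large $r$, we have $\nu(J)\ge c$ and $J_\natural$ is acyclic in negative degrees. The first assertion follows from Lemma \ref{Lowest}(1). For the second, filter $J_\natural$ by the terms of $F$. The summand $\Lambda$ contributes $D_\natural$, which lives in non-negative degrees. A summand $R_{\alpha\beta}\langle d\rangle$ contributes $e_\beta De_\alpha\langle d\rangle$, whose cohomology lies in degrees greater than $r+d$. This proves the claim. Fix such an $r$. Then
\[
H^*(E_\natural)_{-2}\cong H^*(F_\natural)_{-2}\ne0 .
\]

All terms of $E$, $F$ and $J$ are projective as left modules and as right modules. So, up to homotopy, $E^{\otimes m}$ is an iterated extension of cohomological shifts of $m$-fold tensor products with factors $F$ and $J$. Consider such a product with $j$ factors $J$. The other factors form $j+1$ blocks, possibly empty. By \eqref{slow} and Lemma \ref{Lowest}(1), the value of $\nu$ on this product is at least
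\[
-\lambda(m-j)-(j+1)c+jc\ \ge\ -\lambda m-c .
\]
Hence $\nu(E^{\otimes m})\ge-\lambda m-c$. For $m>nc$ this exceeds $-2m$, which contradicts Proposition \ref{Projective}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Length}]
Let $w$ be a word for $g$. Replacing $g$ by $g^{-1}$ exchanges statements (1) and (2). So by Proposition \ref{Detect} we may assume that $(F_w)_\natural$ has cohomology in degree $-2$. Proposition \ref{Growth} gives $\nu(F_w^{\otimes n})\le-2n$ for all $n\ge1$.

Let $u$ be a word for $g^n$ with $q$ negative letters. The complex of a positive letter lives in degrees $\ge0$, and that of a negative letter in degrees $\ge-2$. Hence $\nu(F_u)\ge-2q$. Since $\nu$ is unchanged by extending scalars from $\Q$ to $\C$, Theorem \ref{Faithful}(1) gives $\nu(F_u)=\nu(F_w^{\otimes n})$. Therefore $q\ge n$, which is (2).

If the exponent sum of $g$ is zero, then $u$ has as many positive letters as negative ones, so its length is at least $2n$.
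\end{proof}

\section{Parabolic subgroups and automatic continuity}

\subsection{Proof of Theorem \ref{Parabolic}}

\begin{proof}[Proof of Theorem \ref{Parabolic}]
We begin with (2). By Lemma \ref{Complement} we can write $g=au$ with $a\in A_X$ and $u\in U_X$. Here $u\ne1$, because $g\notin A_X$. Since $A_X$ is normal in $N_X$, we have $A_Xg^n=A_Xu^n$. Let $y$ be an element of this coset. As $u^n\in U_X$, the same lemma shows that
\[
u^n=\pi_X(y)^{-1}y .
\]
Take a shortest word for $y$, with $p$ positive and $q$ negative letters. Then $\pi_X(y)^{-1}$ has a word with at most $q$ positive and at most $p$ negative letters. So $u^n$ has a word with at most $p+q$ letters of each sign. Theorem \ref{Length} gives $|y|=p+q\ge n$.

For (1), suppose that $g^n\in A_X$, and consider
\[
Q=\bigcap_{i=0}^{n-1}g^iA_Xg^{-i}.
\]
This subgroup contains $g^n$ and is normalized by $g$. By Theorem \ref{Intersection} it has the form $Q=cA_Yc^{-1}$ with $Y\subset V(\Gamma)$ and $c\in A_\Gamma$. The element $h=c^{-1}gc$ normalizes $A_Y$, and the coset $A_Yh^n$ contains the identity. By (2) this forces $h\in A_Y$. Hence $g\in Q\subset A_X$, a contradiction.
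\end{proof}

\begin{proof}[Proof of Corollary \ref{Root}]
By Theorem \ref{Parabolic}(1) and conjugation, an element with a positive power in a parabolic subgroup $P$ lies in $P$. Together with Theorem \ref{Intersection}, this gives property (Root). If $H_0$ has finite index in $H$, then every element of $H$ has a positive power in $H_0$. So $H_0\subset P$ implies $H\subset P$.
\end{proof}

\subsection{Proof of Theorem \ref{Slender}}

We use the following characterization, due to Corson and Varghese.

\begin{theorem}[\cite{CV}]\label{Nunke}
A group is $lcH$-slender if and only if it is torsion-free and contains neither $\Q$ nor the group of $p$-adic integers for any prime $p$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{Slender}]
By Theorem \ref{Length}, the group $A_\Gamma$ is torsion-free, and a non-trivial element $g$ has no $n$-th root for $n>|g|$. Hence $A_\Gamma$ does not contain $\Q$. Being countable, it does not contain the $p$-adic integers. By Theorem \ref{Nunke}, the homomorphism $\psi$ is continuous for the discrete topology on $A_\Gamma$, so its kernel is open.

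An open subgroup of $L$ contains the identity component $L^\circ$. If $L$ is almost connected, then $\psi(L)$ is therefore a discrete quotient of the compact group $L/L^\circ$. It is finite, and hence trivial.
\end{proof}

\end{document}
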